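\documentclass[10pt]{article}
\usepackage{amsmath,latexsym,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\proof}{\noindent{\sc Proof : }}
\newcommand{\rmk}{\medskip\noindent{\sc Remark: }}
\newcommand{\qed}{{\sc Q.e.d.}\medskip}
\newcommand{\grf}{\pi_1(S)}
\newcommand{\bgrf}{\partial_\infty\pi_1(S)}
\newcommand{\R}{\mathbb R}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sign}}
\begin{document}
\title{Cross Ratios, Geodesic Currents and the Density of Hitchin Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, up to scale, the period spectra of Hitchin representations of a closed surface group in $PSL(n,\R)$ become dense in the space of all geodesic currents as $n$ tends to infinity. In particular they approximate every negatively curved metric, which answers the rescaled form of a question of Labourie. We also prove that every weighted multicurve, simple or not, lies in the boundary of the $n$-th Hitchin component for all large $n$.
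\end{abstract}

\section{Introduction}

Let $S$ be a closed connected oriented surface of genus at least 2, and let $\bgrf$ be the circle at infinity of its fundamental group. Following Labourie \cite{L2}, a {\em strict cross ratio} is a $\grf$-invariant H\"older function of four points $(x,y,z,t)$ of this circle, with $x\neq t$ and $y\neq z$, such that
\begin{gather*}
b(x,y,z,t)=b(z,t,x,y)=b(x,y,z,w)\,b(x,w,z,t)=b(x,y,w,t)\,b(w,y,z,t),\\
b=0\iff x=y\hbox{ or }z=t,\qquad b=1\iff x=z\hbox{ or }y=t.
\end{gather*}
We call $b$ {\em symmetric} if also $b(x,y,z,t)=b(y,x,t,z)$. The cross ratio of a negatively curved metric is symmetric.

An {\em $n$-Hitchin representation} is a homomorphism $\rho$ from $\grf$ to $PSL(n,\R)$ that can be deformed to a cocompact representation in the irreducible $PSL(2,\R)$ \cite{H}. It has limit curves $\xi$ and $\xi^*$ in projective space and in its dual \cite{L1}. These define a strict cross ratio $b_\rho$, whose periods we denote by $l_\rho$:
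$$
b_\rho(x,y,z,t)=\frac{\langle\xi(x),\xi^*(y)\rangle\langle\xi(z),\xi^*(t)\rangle}{\langle\xi(x),\xi^*(t)\rangle\langle\xi(z),\xi^*(y)\rangle},
\qquad
l_\rho(\gamma)=\log\Big\vert\frac{\lambda_{max}(\rho(\gamma))}{\lambda_{min}(\rho(\gamma))}\Big\vert .
$$
The main theorem of \cite{L2} characterises the cross ratios $b_\rho$, for each $n$, by determinantal relations. The same article places all Hitchin components and all negatively curved metrics in one infinite dimensional character variety. It then asks for the closure of the union of the Hitchin components, and whether this closure contains the negatively curved metrics.

A change of scale has to be allowed here. Without it, an entropy bound of Potrie and Sambarino \cite{PS} forces a negative answer (see Paragraph \ref{negcurv}). We show that with it, the determinantal relations leave no trace on the periods when $n$ goes to infinity.

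\subsubsection*{The closure of the Hitchin components}

A {\em geodesic current} is a $\grf$-invariant Radon measure on the space of unoriented geodesics of the universal cover of $S$. We write $i$ for Bonahon's intersection form. Martone and Zhang \cite{MZ} associate to a Hitchin representation $\rho$ a current $\mu_\rho$ such that $i(\mu_\rho,\gamma)=l_\rho(\gamma)$ for all $\gamma$.

\begin{theorem}\label{density}
Let $\mu$ be a geodesic current. There exist, for every $n\geq2$, an $n$-Hitchin representation $\rho_n$ and a number $s_n>0$ such that
$$\lim_{n\to\infty}s_n\,\mu_{\rho_n}=\mu .$$
For $n$ even, $\rho_n$ takes values in $PSp(n,\R)$.

Consequently, the pointwise limits of the functions $s\,l_\rho$, where $s>0$ and $\rho$ is a Hitchin representation of any dimension, are exactly the functions $i(\mu,\cdot)$.
\end{theorem}

\begin{coro}\label{corintro}
\begin{enumerate}
\item Let $g$ be a negatively curved metric on $S$, with length spectrum $l_g$, and let $\epsilon>0$. For every large enough $n$, there exist an $n$-Hitchin representation $\rho$ and $s>0$ such that
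$$\forall\gamma\in\grf,\quad(1-\epsilon)\,l_g(\gamma)\leq s\,l_\rho(\gamma)\leq(1+\epsilon)\,l_g(\gamma).$$
\item Let $b$ be a symmetric strict cross ratio. There exist Hitchin representations $\rho_k$ and numbers $s_k>0$ such that $\vert b_{\rho_k}\vert^{s_k}$ converges to $\vert b\vert$, locally uniformly on quadruples of distinct points.
\end{enumerate}
\end{coro}

Jyothis and Mart\'\i nez-Granado \cite{JM} have shown that negatively curved metrics are not dense among currents. The closure of the Hitchin components is therefore strictly larger than that of the metrics.

\subsubsection*{Multicurves as boundary points}

Theorem \ref{density} follows from a sharper statement in fixed dimension. A {\em weighted multicurve} is a finite positive combination of closed geodesics. They need be neither simple nor disjoint.

\begin{theorem}\label{boundary}
Let $c$ be a weighted multicurve. For every large enough $n$, there is a family of $n$-Hitchin representations $\rho_\tau$, with values in $PSp(n,\R)$ if $n$ is even, such that
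$$\lim_{\tau\to\infty}\tau^{-2}\mu_{\rho_\tau}=c .$$
\end{theorem}

For $n=2$ the boundary currents are the measured laminations \cite{Bo2}. Boundary currents in higher rank are studied in \cite{BIPP,MZ}. Rays of cubic differentials are analysed in \cite{LTW,R1}, rays of quartic differentials in \cite{OT,Ma}, and related Finsler metrics for all $n$ in \cite{PSh}. The closest work is that of Reid \cite{R2}. He bounds, in terms of $n$, the number of pairwise crossing geodesics in the support of a boundary current, and asks which multicurves occur. By his bound, $n$ has to depend on $c$ in Theorem \ref{boundary}.

For a simple curve, one would obtain such a family by bending \cite{Go}. The difficulty is to bend along curves that cross. We first make all the curves straight for the flat metric of a holomorphic $n$-differential $q$. Far along the ray of $q$, the Hitchin connection is almost diagonal, as shown by Collier--Li \cite{CL} and Mochizuki \cite{Mo}. In the diagonal frame the bendings commute, up to an exponentially small curvature, which we remove by a fixed point argument. Working with abelian data on a spectral cover is an idea taken from \cite{GMN}, and correcting an almost solution is in the spirit of \cite{MSWW}.

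One question remains open here: which {\em non-symmetric} cross ratios are limits of rescaled Hitchin cross ratios? We show in Paragraph \ref{crossratios} that some are not, but we do not characterise them. Also, all our limits are taken in the topologies stated above, and we make no claim about H\"older norms.

\subsubsection*{Structure of the article}
\begin{itemize}
\item[\bf\ref{currents}.]{\em Geodesic currents.} Finitely many lengths determine a multicurve.
\item[\bf\ref{flat}.]{\em Flat surfaces.} We straighten a finite family of curves, and build a closed form on the spectral cover.
\item[\bf\ref{higgs}.]{\em Cyclic Higgs bundles.} We prove the asymptotic estimate that we need.
\item[\bf\ref{deform}.]{\em A Deformation Theorem.} We bend along crossing curves.
\item[\bf\ref{proofs}.]{\em Density.} We prove the results stated above.
\item[\bf\ref{app}.]{\em Appendix: almost flat connections.} We prove the correction lemma.
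\end{itemize}

\section{Geodesic currents}\label{currents}

\subsection{Known facts}\label{facts}
We fix a hyperbolic metric on $S$, and denote by $\mathcal G$ the space of unoriented geodesics of the universal cover. Besides the existence of $\mu_\rho$, we use the following results.
\begin{itemize}
\item{\sc [Bonahon \cite{Bo1,Bo2}]} The space of currents, with the weak topology, is metrisable and its projectivisation is compact. Weighted multicurves are dense, and $i$ is continuous and bilinear. The number $i(\mu,\gamma)$ is the mass of the set of geodesics which cross a half-open fundamental segment of the axis of $\gamma$. A set of currents is relatively compact if its intersection numbers with a finite filling family of curves are bounded.
\item{\sc [Otal \cite{O}]} A current is determined by its intersection numbers with closed curves. For every negatively curved metric $g$, there is a current $\mu_g$ with $i(\mu_g,\cdot)=l_g$.
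\end{itemize}

\subsection{Finitely many lengths determine a multicurve}

\begin{lemma}\label{finite}
Let $c$ be a weighted multicurve. There is a finite set $\mathcal T$ of closed curves such that $c$ is the only current $\mu$ satisfying $i(\mu,\gamma)=i(c,\gamma)$ for all $\gamma\in\mathcal T$.
\end{lemma}

\proof Let $C\subset\mathcal G$ be the closed discrete set of lifts of the components of $c$, and let $\ell\notin C$. We first find a neighbourhood $W$ of $\ell$ and three curves such that $\mu(W)=0$ whenever $\mu$ and $c$ have the same intersection numbers with these curves.

Axes are dense in $\mathcal G$. So we can choose $g,h\in\grf$ whose axes cross at a point $o\notin\ell$, such that the closed box $B=[g^-,h^-]\times[g^+,h^+]$ misses $C$ and contains $\ell$ in its interior. Exchanging $g$ and $h$ if necessary, $\ell$ crosses the rays from $o$ to $g^-$ and from $o$ to $h^+$.

For $k$ large, put $\gamma=h^kg^k$, $\sigma_0=[g^{-k}o,o)$, $\sigma_1=[o,h^ko)$ and $\sigma_{j+2}=\gamma\sigma_j$. The union $P$ of the $\sigma_j$ is a quasi-geodesic with constants independent of $k$, whose ends are the fixed points of $\gamma$. Let $A_j$ be the set of geodesics meeting $\sigma_j$ transversally. A geodesic separating the ends of $P$ lies in at least one, and in finitely many, of the $A_j$. Let $E_j\subset A_j$ be the set of such geodesics for which $j$ is the least index. Then $E_0\sqcup E_1$ is a fundamental domain for $\gamma$ in the set of geodesics crossing its axis. Therefore
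\begin{equation}\label{defect}
k\,i(\mu,g)+k\,i(\mu,h)-i(\mu,\gamma)=\mu(A_0\setminus E_0)+\mu(A_1\setminus E_1)\geq\mu(A_0\cap A_1).
\end{equation}
For $k$ large, $A_0\cap A_1$ contains a neighbourhood $W$ of $\ell$.

It remains to see that the left side of (\ref{defect}) vanishes for $\mu=c$. Let $m\in C$ meet $P$. Suppose that $m$ has two points in the union of two consecutive closed segments, or touches $P$ at a corner without crossing it. Then a translate of $m$ lies in $B$, which is excluded. Suppose that two points of $m\cap P$ are separated by a whole segment. By the Morse Lemma, this segment stays at bounded distance from $m$. For $k$ large, a translate of $m$ is then close to the axis of $g$ or of $h$, which is again excluded. Thus $m$ meets $P$ exactly once and crosses it. By periodicity $m$ is not the axis of $\gamma$, so it shares no endpoint with this axis. Hence $m$ lies in a single $A_j$, and it lies in $E_j$. This proves the first step.

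A geodesic whose tangent lines all stay close enough to those of $c$ belongs to $C$. So some compact subset of $\mathcal G\setminus C$ meets every orbit in $\mathcal G\setminus C$. We cover it by finitely many neighbourhoods $W$, and obtain finitely many curves which force $\mu$ to be supported on $C$. Finally, the currents supported on $C$ span a finite dimensional space. By Otal's theorem, finitely many further curves determine the weights. \qed

\section{Flat surfaces}\label{flat}

Let $q$ be a nonzero holomorphic $n$-differential on $S$, and $Z$ its set of zeros. It defines a flat metric $\vert q\vert^{2/n}$ with cone points at $Z$. We write $S_r$ for the set of points at distance at least $r$ from $Z$.

\begin{definition}{\sc [Sheets]}
A {\em sheet} at a point of $S\setminus Z$ is a $(1,0)$-covector $\zeta$ with $\zeta^n=q$. The sheets form an $n$-fold cover $\Sigma$ of $S\setminus Z$. We denote by $X_\zeta$ the unit vector such that $\re\zeta=\langle X_\zeta,\cdot\rangle$.
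\end{definition}

The $X_\zeta$ are parallel, and are the vertices of a regular $n$-gon. Closed geodesics avoiding $Z$ are studied in \cite{Lo,FL}. We need to prescribe a finite family of them.

\begin{proposition}\label{straight}
Let $c_1,\ldots,c_m$ be distinct primitive closed hyperbolic geodesics, with $c_1$ not simple. For every large enough $n$, there exist a complex structure on $S$ and a holomorphic $n$-differential $q$ such that:
\begin{enumerate}
\item each $c_j$ avoids $Z$ and is a geodesic of the flat metric;
\item all crossing angles of these curves lie in $(\pi/n,\pi-\pi/n)$;
\item if $T$ is a unit vector tangent to some $c_j$, the $n$ numbers $\langle X_\zeta,T\rangle$ are distinct;
\item $\Sigma$ is connected.
\end{enumerate}
\end{proposition}

\subsection{A preliminary lemma}

\begin{lemma}\label{cone}
Consider a hyperbolic triangle with small enough sides, and with angles $\alpha_1,\alpha_2,\alpha_3$. If the $\alpha'_k$ are close enough to the $\alpha_k$, there is a flat triangle with the same side lengths, with angles $\alpha'_k$, and with a single interior cone point, whose angle is greater than $2\pi$.
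\end{lemma}

\proof Let $a,b,c$ be the side lengths, $h$ the largest of them, and $p=(a+b+c)/2$. Let $v_1v_2v_3\subset\mathbb C$ be the positively oriented Euclidean triangle with these sides. Let $A$ be its area and $\alpha_k^0$ its angles. We first check Legendre's estimate, uniformly in the shape of the triangle:
\begin{equation}\label{legendre}
\epsilon_k:=\alpha_k^0-\alpha_k=\tfrac13A\,(1+O(h^2)).
\end{equation}
Put $\phi(x)=\log(\sinh x/x)$, an even function with $\phi''(0)=1/3$. For the angle opposite to $a$, the half-angle formulas give
\begin{align*}
2\log\frac{\tan(\alpha^0/2)}{\tan(\alpha/2)}&=\phi(p)+\phi(p-a)-\phi(p-b)-\phi(p-c)\\
&=\int_0^b\!\!\int_0^c\phi''(a-p+x+y)\,dx\,dy=\tfrac13bc\,(1+O(h^2)).
\end{align*}
As a function of $\sigma=\log\tan(\alpha/2)$, the angle $\alpha$ has derivative $\sin\alpha=1/\cosh\sigma$, whose logarithmic derivative is bounded. Since $A=\frac12bc\sin\alpha^0$, we obtain (\ref{legendre}).

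Let $R_k$ be the rotation of angle $\epsilon_k$ about $v_k$, and let $z_0=\sum\epsilon_kv_k/\sum\epsilon_k$. For $z$ within $O(h)$ of the triangle,
$$R_kz-z=\sqrt{-1}\,\epsilon_k(z-v_k)+O(A^2h).$$
So $R_2R_3R_1$ moves $z_0$ by $O(A^2h)$. It is a rotation of angle at least $A/2$, hence its centre $m_3$ is within $O(Ah)$ of $z_0$. The same holds for $m_2=R_1m_3$ and $m_1=R_3m_2$, and we have $m_3=R_2m_1$. By (\ref{legendre}), $z_0$ lies in the triangle, at distance at least $A/2h$ from its sides. For $h$ small, the three points $m_k$ are therefore interior to the triangle.

We glue the triangles $v_1v_2m_3$, $v_2v_3m_1$ and $v_3v_1m_2$ to each other by the rotations $R_k$. The result is a flat triangle with angles $\alpha_k^0-\epsilon_k$, and with one cone point, of angle $2\pi+\sum\epsilon_k$. The points $m_k$ depend continuously on the $\epsilon_k$, so the construction works for all nearby angles. \qed

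\subsection{Proof of Proposition \ref{straight}}

Choose a geodesic triangulation of $S$ whose 1-skeleton contains the $c_j$, and whose triangles are small enough for Lemma \ref{cone}. Orient the $c_j$, and orient the edges compatibly. Identify the tangent plane at each vertex with $\mathbb C$, by an orientation preserving isometry.

At each of its two ends, replace the direction of each oriented edge by a nearby $n$-th root of unity. Use the same root for two consecutive edges of a curve $c_j$. At one self-intersection point of $c_1$, arrange that the ratio of the roots given to two branches is a primitive $n$-th root of unity. Primitive roots become dense in the circle as $n\to\infty$, so all this can be done with errors tending to zero.

The new directions define new angles at the corners of the triangles. They add up to $2\pi$ around each vertex, and to $\pi$ on each side of each branch of each $c_j$. For $n$ large, Lemma \ref{cone} replaces each triangle by a flat one with these angles and the same side lengths. We obtain a flat metric on $S$ with one cone point inside each triangle. It satisfies (1), and it satisfies (2) because the crossing angles are close to the hyperbolic ones.

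Near each vertex we have a flat coordinate $z$, and $dz^n$ takes the value 1 on the unit tangent vector of each adjacent oriented edge. So these local differentials agree under parallel transport along the edges. The complement of the cone points retracts on the 1-skeleton, hence they extend to a parallel $n$-differential on it. Near a cone point of angle $2\pi\theta$, take a holomorphic coordinate $w$ with $z=w^\theta$. The differential is a constant multiple of $w^{n(\theta-1)}dw^n$. It is single valued and $\theta>1$, so it extends holomorphically, with a zero.

Let $q$ be this differential multiplied by $\sqrt{-1}$. If $T$ is a unit vector tangent to $c_j$, the numbers $\zeta(T)$ are the $n$-th roots of $\sqrt{-1}$ or those of $-\sqrt{-1}$. No two of them are conjugate, which gives (3). Finally, $\zeta(T)$ is constant along $c_1$. Going along $c_1$ from one chosen branch to the other therefore multiplies the sheets by a primitive root of unity. This gives (4). \qed

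\subsection{A closed form on the spectral cover}\label{beta}

We keep this flat structure. Let $c=\sum w_jc_j$, with weights $w_j\geq0$. For $r$ small, each $c_j$ is the core of a flat cylinder of width $2r$, isometrically immersed in $S\setminus Z$. Let $y\in[-r,r]$ be the transverse coordinate and $\nu=\partial_y$. Let $\chi\geq0$ be a smooth function with integral 1 and compact support in $(-r,r)$. For a sheet $\zeta$ at a point $x$, we set
$$
\beta_\zeta=\frac12\sum w_j\,\sgn\langle X_\zeta,\nu\rangle\,\chi(y)\,dy ,
$$
where the sum runs over all the preimages of $x$ in all the cylinders. The numbers $\langle X_\zeta,\nu\rangle$ are locally constant, so $\beta$ is a smooth closed 1-form on $\Sigma$. For $n$ even, $\beta_{-\zeta}=-\beta_\zeta$.

We fix $r_0>0$ such that the cylinders lie in $S_{r_0}$, and such that the closed balls of radius $r_0$ about the zeros are disjoint Euclidean cones.

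\begin{lemma}\label{betalemma}
\begin{enumerate}
\item For two sheets at the same point, $(\beta_\zeta-\beta_{\zeta'})(X_\zeta-X_{\zeta'})\geq0$.
\item Orient $c_k$ in either way, with unit tangent $T$. Let $\zeta_0$ be the sheet along $c_k$ which maximises $\langle X_\zeta,T\rangle$. Then $\beta_{\zeta_0}(T)\geq\beta_\zeta(T)$ for every sheet $\zeta$, and
$$\int_{c_k}\beta_{\zeta_0}=\tfrac12\,i(c,c_k).$$
\end{enumerate}
\end{lemma}

\proof The first point holds term by term, because the sign function is nondecreasing.

For the second, each passage of $c_k$ in a cylinder is straight. Either it is parallel to the core, and contributes nothing, or it crosses the whole cylinder and meets the core once. In the latter case, the angle between $X_{\zeta_0}$ and $T$ is at most $\pi/n$. So Proposition \ref{straight}(2) gives $\sgn\langle X_{\zeta_0},\nu\rangle=\sgn\langle T,\nu\rangle$. The corresponding term of $\beta_{\zeta_0}(T)$ is $\frac12w_j\chi(y)\vert dy(T)\vert$. This is the largest possible value, and its integral is $w_j/2$. The number of such passages in the cylinder of $c_j$ is $i(c_j,c_k)$, since the $c_j$ are hyperbolic geodesics. \qed

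\section{Cyclic Higgs bundles}\label{higgs}

Let $G=Sp(n,\R)$ if $n$ is even, and $G=SL(n,\R)$ if $n$ is odd. The next proposition is a form of the asymptotics of \cite{CL,Mo}. We include a proof of the version that we use.

\begin{proposition}\label{wkb}
Let $q$ be a nonzero holomorphic $n$-differential. For each $\tau\geq1$, there is a real vector bundle $V$ on $S$ with structure group $G$, and a flat $G$-connection $\nabla^\tau$ with Hitchin holonomy, with the following property. Over $S\setminus Z$, the bundle $V$ is an orthogonal sum of Euclidean lines $L_\zeta$ indexed by the sheets. In local frames made of unit vectors of these lines,
$$\nabla^\tau=d+2\tau\diag(\re\zeta)+R_\tau .$$
For each $r>0$ there is $\kappa(r)>0$ such that $R_\tau$, and each of its derivatives, is $O(e^{-\kappa(r)\tau})$ on $S_r$. The frames can be chosen to be $G$-frames. For $n$ even, the symplectic form pairs $L_\zeta$ with $L_{-\zeta}$.
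\end{proposition}

We call these frames {\em sheet frames}. Two of them differ by a constant signed permutation.

\medskip
\proof Let $K$ be the canonical bundle, and let $E=\bigoplus_{j=1}^nK^{(n+1-2j)/2}$. Let $\varphi$ be the Higgs field which sends each summand to the next by $1$, and the last to the first by $\tau^nq$. By Hitchin \cite{H}, there is a Hermitian metric $H$ on $E$ such that $\nabla^\tau=\nabla_H+\varphi+\varphi^*$ is flat, with Hitchin holonomy. By Baraglia \cite{Ba}, the summands are orthogonal for $H$, and dual summands carry dual metrics.

Take a local coordinate with $q=dz^n$. Let $e^{\psi_j}$ be the squared norm of $(\tau\,dz)^{(n+1-2j)/2}$, and let $e_j$ be the corresponding unit vector. Thus $\psi_{n+1-j}=-\psi_j$. With indices modulo $n$, put $u_j=\psi_{j+1}-\psi_j$. Then
\begin{equation}\label{conn}
\nabla^\tau e_j=\tfrac12(\partial\psi_j-\bar\partial\psi_j)\,e_j+\tau e^{u_j/2}e_{j+1}\,dz+\tau e^{u_{j-1}/2}e_{j-1}\,d\bar z ,
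\end{equation}
and flatness reads
\begin{equation}\label{toda}
\Delta\psi_j=4\tau^2(e^{u_{j-1}}-e^{u_j}).
\end{equation}
By (\ref{conn}), the antilinear involution $e_j\mapsto e_{n+1-j}$ is parallel. Let $V$ be its fixed bundle. For $n$ even, the form $\Omega(e_j,e_k)=\sqrt{-1}\,(-1)^j\delta_{j+k,n+1}$ is parallel, and real on $V$.

For $\omega^n=1$, the vector $n^{-1/2}\omega^{1/2}\sum_j\omega^{-j}e_j$ is a unit vector of $V$. It is an eigenvector, with eigenvalue $\omega$, of the shift $P:e_j\mapsto e_{j+1}$. Let $L_\zeta$ be the line that it spans, where $\zeta=\omega\,dz$. This does not depend on $z$, because $P\,dz$ is obtained from $\varphi$ by normalising its $n$ components. The form $\Omega$ pairs $L_\zeta$ only with $L_{-\zeta}$, and takes the values $\pm1$ on their unit vectors. Moreover $P\,dz+P^*d\bar z$ acts on $L_\zeta$ as $2\re\zeta$. By (\ref{conn}), it remains to show that the $\psi_j$ and their derivatives are exponentially small on $S_r$.

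Since $\sum u_j=0$, the function $f=\sum e^{u_j}-n$ is nonnegative. By (\ref{toda}),
$$
\Delta f\geq\sum e^{u_j}\Delta u_j=4\tau^2\sum(e^{u_j}-e^{u_{j+1}})^2\geq a^2\tau^2(f+f^2),
$$
where $a>0$ depends only on $n$. Indeed, on the hyperplane $\sum u_j=0$, the last two expressions vanish only at the origin. There both are comparable to $\tau^2\vert u\vert^2$, and at infinity both are comparable to $\tau^2\max e^{2u_j}$.

A point of $S_r$ is the centre of an immersed flat disc $\vert z\vert<r$. On this disc,
$$\Phi=32\,r^2(a\tau)^{-2}(r^2-\vert z\vert^2)^{-2}$$
satisfies $\Delta\Phi\leq a^2\tau^2\Phi^2$ and is infinite on the boundary. By the maximum principle $f\leq\Phi$, so $f$ is bounded by a constant $C(r)$ on $\vert z\vert\leq r/2$. On this smaller disc, write $z=x+\sqrt{-1}\,y$ and compare $f$ with
$$C(r)\,\frac{\cosh(a\tau x)+\cosh(a\tau y)}{\cosh(a\tau r/3)} .$$
We get $f(0)\leq2C(r)/\cosh(a\tau r/3)$. Hence the $u_j$, and so the $\psi_j$, are exponentially small on $S_r$, for every $r$. Interior elliptic estimates for (\ref{toda}) extend this to their derivatives, at the cost of powers of $\tau$. \qed

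\section{A Deformation Theorem}\label{deform}

This section is devoted to the following result.

\begin{theorem}\label{deformtheo}
Let $c$ be a weighted multicurve and $\mathcal T$ a finite set of closed curves. For every large enough $n$ and every large enough $\tau$, there is an $n$-Hitchin representation $\rho_\tau$ which lifts to $G$, such that, as $\tau\to\infty$,
$$\forall\gamma\in\mathcal T,\quad l_{\rho_\tau}(\gamma)=\tau^2\,i(c,\gamma)+O(\tau).$$
\end{theorem}

Both sides are homogeneous under taking powers of $\gamma$, so we may assume that the curves in $\mathcal T$ are primitive. Let $c_1,\ldots,c_m$ consist of the components of $c$, the curves of $\mathcal T$, and one nonsimple geodesic. We write $c=\sum w_jc_j$, where some weights are zero. We fix $n$ and $q$ as in Proposition \ref{straight}, and $\beta$ and $r_0$ as in Paragraph \ref{beta}.

\subsection{Almost flat connections}

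Let $\bar\beta$ be the average of the $\beta_\zeta$ over the sheets. This is a closed form on $S$, which is zero for $n$ even. The form $B=\diag(\beta_\zeta-\bar\beta)$ takes values in the adjoint bundle $\mathfrak g_V$ of $V$, and is supported in $S_{r_0}$. We consider the $G$-connections
$$D_t=\nabla^\tau+tB,\qquad0\leq t\leq\tau^2 .$$
In sheet frames,
\begin{equation}\label{split}
D_t=d+\diag(\alpha_\zeta)+R_\tau,\qquad\alpha_\zeta=2\tau\re\zeta+t(\beta_\zeta-\bar\beta).
\end{equation}
Since $B$ is closed and diagonal, the curvature of $D_t$ is $F_t=t\,[R_\tau\wedge B]$. It is supported in $S_{r_0}$, and
\begin{equation}\label{curv}
\Vert F_t\Vert_{C^1}=O(\tau^2e^{-\kappa(r_0)\tau}).
\end{equation}

\subsection{A Poincar\'e inequality}

The next lemma shows that $\mathfrak g_V$ has no almost parallel section. The point is that the constant does not depend on $t$.

\begin{lemma}\label{poincare}
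Let $0<\delta<r_0/2$. There is $C$ such that, for $\tau$ large, for every $t\geq0$ and every section $f$ of $\mathfrak g_V$,
$$\sup_{S_\delta}\vert f\vert\leq C\sup_{S_\delta}\vert D_tf\vert .$$
\end{lemma}

\proof Let $D^0=d+\diag(\alpha_\zeta)$. Since $R_\tau$ tends to zero uniformly on $S_\delta$, it suffices to prove the inequality for $D^0$. The entries of $D^0f$ are
$$(D^0f)_{\zeta\zeta'}=df_{\zeta\zeta'}+(\alpha_\zeta-\alpha_{\zeta'})f_{\zeta\zeta'} .$$

The diagonal entries define a function on the part of $\Sigma$ above $S_\delta$. This part is compact and connected, by Proposition \ref{straight}(4). The function has zero sum on each fibre, and its differential is $(D^0f)_{\zeta\zeta}$. Hence it is bounded by $C\sup\vert D^0f\vert$.

Let now $\zeta\neq\zeta'$ be two sheets at $x\in S_\delta$. We continue them along paths, and put $\theta=\alpha_\zeta-\alpha_{\zeta'}$ and $Y=X_{\zeta'}-X_\zeta$. Note that $\vert Y\vert\geq2\sin(\pi/n)$. We claim that there is a path in $S_\delta$, starting at $x$ and of uniformly bounded length, along which
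\begin{equation}\label{path}
\theta\leq0\hbox{ pointwise},\qquad\int\theta\leq-a\tau,
\end{equation}
where $a>0$ depends only on $n$ and $r_0$.

Suppose first that $x$ is within $r_0/2$ of a zero of $q$. In the ball of radius $r_0$ about this zero, $\beta$ vanishes. In polar coordinates $(\varrho,\phi)$, with $\phi$ real, $\theta$ is then the differential of $-2\tau\vert Y\vert\varrho\cos(\phi-\phi_0)$. We turn at constant radius, through an angle at most $\pi$, until the cosine has increased to 1. Then we go radially outwards up to radius $r_0$. This path satisfies (\ref{path}).

Otherwise, we move in a straight line in the direction $Y$. By Lemma \ref{betalemma}(1), $\theta(Y)\leq-2\tau\vert Y\vert^2$. If we can travel a distance 1 inside $S_{r_0/2}$, we are done. If not, we stop at distance $r_0/2$ from a zero, and continue as in the first case. This proves the claim.

Let $\Theta\leq0$ be the primitive of $\theta$ along the path which vanishes at $x$. Integrating $d(e^\Theta f_{\zeta\zeta'})=e^\Theta(D^0f)_{\zeta\zeta'}$, we get
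$$\vert f_{\zeta\zeta'}(x)\vert\leq e^{-a\tau}\sup_{S_\delta}\vert f\vert+C\sup_{S_\delta}\vert D^0f\vert .$$
For $\tau$ large, the first term on the right is absorbed, and the lemma follows. \qed

\subsection{Correction to a flat connection}

We now apply Lemma \ref{correction} of the Appendix. Given $\delta<r_0/2$, we cover $S$ by the discs $U_p$ of radius $2\delta$ about the zeros $p$, and by finitely many flat discs contained in $S_\delta$. On the latter discs we use sheet frames. There the connection forms, and each of their derivatives, are $O(\tau^2)$.

On $U_p$ we have $D_t=\nabla^\tau$, which is flat. We use a parallel frame which agrees with a sheet frame at one point $x_p$ of the annulus $U_p\cap S_\delta$. Any point of this annulus is joined to $x_p$, inside the annulus, by a path of length $O(\delta)$. For $\tau$ large, the connection form (\ref{split}) has norm at most $3\tau$ there. So the transition functions and their first three derivatives are bounded by a power of $\tau$ times $e^{O(\delta\tau)}$.

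It follows that, for $\tau$ large in terms of $\delta$, all the $D_t$ are $N$-bounded in the sense of Definition \ref{bounded}, where
$$N=e^{C_0\delta\tau}\quad\hbox{and $C_0$ does not depend on $\delta$.}$$
On $U_p$, in the parallel frame, $\vert f\vert\leq\vert f(x_p)\vert+C\sup\vert D_tf\vert$. Together with Lemma \ref{poincare}, this gives $\Vert f\Vert_{C^0}\leq N\Vert D_tf\Vert_{C^0}$ on the whole of $S$.

Let $k$ be the exponent in Lemma \ref{correction}. We choose $\delta$ such that $kC_0\delta<\kappa(r_0)/2$. By (\ref{curv}), $N^k\Vert F_t\Vert_{H^1}$ tends to 0 as $\tau\to\infty$, uniformly in $t\leq\tau^2$. For $\tau$ large, the lemma thus provides flat $G$-connections $D_t+a_t$, continuous in $t$, with $a_0=0$ and
$$\lim_{\tau\to\infty}\ \sup_{t\leq\tau^2}\Vert a_t\Vert_{C^0}=0 .$$
Their holonomies form a continuous path starting at the holonomy of $\nabla^\tau$. Hence they are all Hitchin representations. We define $\rho_\tau$ to be the holonomy for $t=\tau^2$.

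\subsection{Proof of Theorem \ref{deformtheo}}

It remains to compute the periods. Orient $c_k$, with unit tangent $T$ and flat length $\ell$. Each sheet closes up along $c_k$, since $\zeta(T)$ is constant. In a sheet frame, parallel transport in the direction $-T$ is given by an equation
$$\dot v=\big(\diag(\alpha_\zeta(T))+\mathcal E\big)\,v,\qquad\eta:=\sup\vert\mathcal E\vert\to0\hbox{ as }\tau\to\infty,$$
followed by a diagonal matrix of signs when the curve closes up.

Let $\zeta_0$ be as in Lemma \ref{betalemma}(2). By that lemma and Proposition \ref{straight}(3), for $\tau$ large we have, at every point of $c_k$,
$$\alpha_{\zeta_0}(T)\geq\alpha_\zeta(T)+1\quad\hbox{for all }\zeta\neq\zeta_0 .$$
Write $v=(v_0,v')$, where $v_0$ is the $\zeta_0$-component. For $\eta$ small, the cone $\vert v'\vert\leq\vert v_0\vert$ is preserved. Inside it, the derivative of $\log\vert v_0\vert$ is within $2\eta$ of $\alpha_{\zeta_0}(T)$. Going around $c_k$ many times, we see that the logarithm of the spectral radius of the holonomy is at least $\int_{c_k}\alpha_{\zeta_0}-2\eta\ell$. By Gronwall's inequality, it is at most $\int_{c_k}\alpha_{\zeta_0}+\eta\ell$. By Lemma \ref{betalemma}(2), it is therefore equal to
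$$\tau^2\Big(\tfrac12\,i(c,c_k)-\int_{c_k}\bar\beta\Big)+O(\tau).$$
The period $l_{\rho_\tau}(c_k)$ is the sum of these quantities for the two orientations of $c_k$. The terms in $\bar\beta$ cancel, and the theorem follows. \qed

\section{Density}\label{proofs}

\subsection{Proof of Theorems \ref{boundary} and \ref{density}}

Let $c$ be a weighted multicurve. Let $\mathcal T$ be given by Lemma \ref{finite}, and enlarge it so that it fills $S$. Let $\rho_\tau$ be given by Theorem \ref{deformtheo}. The currents $\tau^{-2}\mu_{\rho_\tau}$ stay in a compact set as $\tau\to\infty$. Each of their limit points has the same intersection numbers as $c$ with the curves of $\mathcal T$, hence is equal to $c$. This proves Theorem \ref{boundary}.

Let now $\mu$ be any current, and let $c^k$ be weighted multicurves converging to $\mu$. Choose an increasing sequence $n_k$ such that Theorem \ref{boundary} applies to $c^k$ for all $n\geq n_k$. For $n_k\leq n<n_{k+1}$, choose $\rho_n$ and $s_n$ such that $s_n\mu_{\rho_n}$ is within $1/k$ of $c^k$, for a fixed distance defining the topology. For $n<n_1$, take Fuchsian representations. Then $s_n\mu_{\rho_n}\to\mu$, and so $s_nl_{\rho_n}\to i(\mu,\cdot)$.

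Conversely, suppose that a sequence of functions $s\,l_\rho$ converges pointwise. The currents $s\,\mu_\rho$ then subconverge to a current $\mu$, and the limit is $i(\mu,\cdot)$. This proves Theorem \ref{density}. \qed

\subsection{Negatively curved metrics}\label{negcurv}

We prove Corollary \ref{corintro}(1). The spectrum $l_g$ is bounded below by a multiple of the hyperbolic one, so $i(\mu_g,\nu)>0$ for every nonzero current $\nu$. The function $(\mu,[\nu])\mapsto i(\mu,\nu)/i(\mu_g,\nu)$ is continuous, and $[\nu]$ ranges over a compact space. Therefore, if $s_n\mu_{\rho_n}\to\mu_g$, then $s_nl_{\rho_n}/l_g$ tends to 1 uniformly. \qed

\rmk Rescaling cannot be avoided. By \cite{PS}, the exponential growth rate of the number of conjugacy classes with $l_\rho(\gamma)\leq L$ is at most $1/(n-1)$. If $l_{\rho_k}\to l_g$ pointwise, the currents converge to $\mu_g$, and the ratios converge uniformly as above. So $g$ has entropy at most 1. This excludes, for instance, the metrics of constant curvature $-4$.

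\subsection{Cross ratios}\label{crossratios}

We prove Corollary \ref{corintro}(2). Say that a quadruple $(x,y,z,t)$ is {\em unlinked} if $x,z$ and $y,t$ are the endpoints of two disjoint closed arcs $I$ and $J$. Let $b$ be a strict cross ratio. By the axioms and connectedness, $0<b(x,y,z,t)<1$ when the points are cyclically ordered as $x,y,t,z$, in either direction. Exchanging $y$ and $t$ inverts $b$. Hence $\vert\log b\vert$ is an additive function of the box $I\times J$.

If $b$ is symmetric, this function defines a current $\mu_b$, whose intersection numbers are the periods of $b$ (see \cite{MZ}). Since $b$ is continuous, boundaries of boxes have zero mass. If $\rho$ is symplectic, then $\xi^*=\Omega(\xi,\cdot)$. So $b_\rho$ is symmetric, and $\mu_{b_\rho}=\mu_\rho$ by Otal's theorem.

Apply Theorem \ref{density} to $\mu_b$, with $n$ even. Then $s_n\log b_{\rho_n}\to\log b$ on unlinked quadruples. The convergence is locally uniform, because these functions are monotone in each variable and the limit is continuous.

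For the other quadruples we use the triple ratio. On a finite set of points, any strict cross ratio can be written as
$$b(x,y,z,t)=\frac{K(x,y)K(z,t)}{K(x,t)K(z,y)},\qquad K(x,y)=b(x,y,x_0,y_0),$$
with auxiliary points $x_0$ and $y_0$. Put $A(y,z)=\log\vert K(y,z)/K(z,y)\vert$. Then
\begin{equation}\label{triple}
T_b(y,z,t):=\log\Big\vert\frac{b(x,y,z,t)}{b(x,y,t,z)\,b(x,z,y,t)}\Big\vert=A(y,z)+A(z,t)+A(t,y).
\end{equation}
Replacing $b(x,y,z,t)$ by $b(y,x,t,z)$ transposes $K$, and changes the sign of $T_b$. So $T_b=0$ for symmetric $b$. If $(x,y,z,t)$ is linked, the two quadruples in the denominator of (\ref{triple}) are unlinked. The convergence for linked quadruples follows. \qed

\rmk The symmetry hypothesis cannot simply be dropped. Extended by zero to degenerate triples, $T_b$ is an invariant cocycle. Restricted to a free orbit in $\bgrf$, it defines a class in $H^2(\grf,\R)$; compare \cite{L2,R2}. For $b=b_\rho$ this class vanishes. Indeed, we may take $K=\langle\xi,\xi^*\rangle$, with lifts along the orbit which are equivariant up to sign, and then $A$ is invariant. The value of the class on the fundamental cycle is a finite linear combination of values of $\log\vert b\vert$. So it also vanishes for every limit of rescaled Hitchin cross ratios.

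Now let $b$ be the cross ratio of a hyperbolic metric. Let $\theta(x,y)$ be the length of the positive arc from $x$ to $y$, the circle having length 1. Put
$$b'(x,y,z,t)=b(x,y,z,t)\,e^{\theta(x,y)+\theta(z,t)-\theta(x,t)-\theta(z,y)} .$$
The exponent depends only on the cyclic order, and vanishes on unlinked quadruples. Hence $b'$ is a strict cross ratio. But $T_{b'}$ is, up to sign, the orientation cocycle, whose class is nonzero. So $b'$ is not such a limit.

\section{Appendix: almost flat connections}\label{app}

This appendix is independent of the rest of the article. We fix a smooth Riemannian metric on $S$ and a finite cover by coordinate discs. The group $G$ is $SL(n,\R)$ or $Sp(n,\R)$, and $H^j$ denotes the $L^2$ Sobolev space of order $j$.

\begin{definition}\label{bounded}{\sc [Bounded connection]}
A connection $D$ on a $G$-bundle is {\em $N$-bounded}, with respect to given trivialisations over the discs, if the transition functions and the connection forms have $C^3$-norm at most $N$. All norms of sections are computed in these trivialisations.
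\end{definition}

\begin{lemma}\label{correction}
There is an exponent $k$, depending only on $n$, such that the following holds when $N$ is large enough in terms of the fixed data. Let $D$ be $N$-bounded, with curvature $F$. Assume that $\Vert F\Vert_{H^1}\leq N^{-k}$, and that
$$\Vert f\Vert_{C^0}\leq N\Vert Df\Vert_{C^0}$$
for every section $f$ of the adjoint bundle. Then there is a smooth form $a$ such that $D+a$ is a flat $G$-connection and
$$\Vert a\Vert_{C^0}\leq N^k\Vert F\Vert_{H^1}.$$
If $D$ varies continuously in the $C^3$ topology, with fixed trivialisations, then $a$ varies continuously in the $C^0$ topology.
\end{lemma}

\proof We write $x\lesssim y$ when $x\leq N^jy$ for an exponent $j$ depending only on $n$. Constants depending on the fixed data are absorbed, since $N$ is large.

Let $\sigma$ be the endomorphism of the adjoint bundle obtained by averaging, with a fixed partition of unity, the transpositions in the various trivialisations. Then $\langle X,Y\rangle=\tr(\sigma(X)Y)$ is a fibre metric, and $\sigma$ and $\sigma^{-1}$ have $C^3$-norm $\lesssim1$. We define an operator from sections to 2-forms by
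$$Lf=D(*\,\sigma Df),\qquad\hbox{so that}\qquad\int\tr(g\,Lf)=-\int\langle Dg,Df\rangle .$$
In each chart, $\sigma^{-1}\!*L$ is the scalar Laplacian, up to sign, plus lower order terms whose coefficients have $C^1$-norm $\lesssim1$. Put $x=\Vert f\Vert_{L^2}$ and $y=\Vert Lf\Vert_{H^1}$. The interior estimates for the Laplacian, interpolation, and the identity above give
$$\Vert f\Vert_{H^3}\lesssim x+y,\qquad\Vert Df\Vert_{L^2}^2\lesssim xy .$$
By the hypothesis and Agmon's inequality $\Vert u\Vert_{C^0}^2\leq C\Vert u\Vert_{L^2}\Vert u\Vert_{H^2}$, we obtain
$$x^2\lesssim\Vert Df\Vert_{C^0}^2\lesssim(xy)^{1/2}(x+y).$$
If $x\geq y$, this reads $x^2\lesssim x^{3/2}y^{1/2}$. So $x\lesssim y$ in all cases, and $\Vert f\Vert_{H^3}\lesssim\Vert Lf\Vert_{H^1}$.

The operator $L$ is elliptic, formally self-adjoint for the trace pairing, and injective. It is therefore an isomorphism from $H^3$ to $H^1$. Then $Q=*\,\sigma DL^{-1}$ maps 2-forms of class $H^1$ to 1-forms of class $H^2$, with norm $\lesssim1$, and $DQ\psi=\psi$.

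The curvature of $D+Q\psi$ is $F+\psi+Q\psi\wedge Q\psi$. Since $H^2$ is an algebra in dimension two,
$$\Vert Q\psi\wedge Q\psi'\Vert_{H^1}\lesssim\Vert\psi\Vert_{H^1}\Vert\psi'\Vert_{H^1}.$$
For $k$ large, the map $\psi\mapsto-F-Q\psi\wedge Q\psi$ is thus a contraction of the ball of radius $2N^{-k}$ in $H^1$. Its fixed point satisfies $\Vert\psi\Vert_{H^1}\leq2\Vert F\Vert_{H^1}$, and depends continuously on $D$. It is smooth, because $Q$ gains one derivative. We take $a=Q\psi$, and conclude with the embedding of $H^2$ in $C^0$, after increasing $k$. \qed

\end{document}
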